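# Integer Programming with Nearly Totally Unimodular Matrices of Bounded Subdeterminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Integer programs with totally unimodular constraint matrices are solvable in polynomial time. A long-standing question asks whether this remains true when all subdeterminants are bounded by a constant. Recently, Aprile et al. studied the question for matrices that become totally unimodular after a constant number of rows and columns are deleted. They answered it when the remaining matrix is the transpose of a network matrix.

In this paper, we remove that restriction: we give a deterministic strongly polynomial algorithm for every totally unimodular remainder and every linear objective. We first show that the additional rows can be replaced by congruences. We then solve the congruence-constrained problem along Seymour's decomposition. The main technical contribution is a pair of theorems on the structure of optimal solutions, one for the cographic parts of the decomposition and one for the graphic parts.

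## 1 Introduction

### 1.1 Background

An integer matrix is *totally $\Delta$-modular* if all its subdeterminants are at most $\Delta$ in absolute value. It is *totally unimodular* (TU) when $\Delta=1$. For a TU matrix $A_0$, the integer program
$$\min\{c^\top x : A_0x\le b,\ x\in\mathbb Z^n\}\tag{IP}$$
is solved by its linear relaxation. It is conjectured that (IP) is solvable in polynomial time for every fixed $\Delta$.

Artmann, Weismantel, and Zenklusen [2] proved the conjecture for $\Delta=2$. For larger $\Delta$, the known results restrict the shape of the matrix. Fiorini, Joret, Weltge, and Yuditsky [7] treated matrices with two nonzero entries in each row, or in each column. Kober [13] allowed a constant number of further rows and columns in the first of these cases. See [6] for recent results on other combinatorial formulations.

Aprile, Fiorini, Joret, Kober, Seweryn, Weltge, and Yuditsky [1] considered *nearly TU* matrices, which become TU after a constant number of rows and columns are deleted. The bound on the subdeterminants is essential here, since one unrestricted row already expresses the knapsack problem. They proved a proximity theorem for the whole class. Their strongly polynomial algorithm covers the *cographic* case, in which the TU part is the transpose of a network matrix. The network case, and with it the general case, was left open.

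### 1.2 Our contribution

We settle the general case.

**Theorem 1.** *Fix $k$ and $\Delta$. Suppose that $A_0$ is totally $\Delta$-modular and becomes TU after at most $k$ rows and at most $k$ columns are deleted. Then (IP) can be solved deterministically in strongly polynomial time.*

The first step is a polyhedral statement (Proposition 7). We write the additional rows as equations and impose them only modulo a suitable constant. We then take the convex hull of the integer solutions and intersect it with the equations themselves. The resulting polytope turns out to be integral, so it suffices to prove the following.

**Theorem 2.** *Fix a finite abelian group $\Gamma$. Given a TU matrix $A$, integer vectors $b,c,l,u$, a homomorphism $\gamma\colon\mathbb Z^n\to\Gamma$, and $g^*\in\Gamma$, one can solve*
$$\min\{c^\top x: Ax=b,\ l\le x\le u,\ \gamma(x)=g^*,\ x\in\mathbb Z^n\}$$
*deterministically in polynomial time.*

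The degrees of the polynomials depend on the fixed parameters and are very large. The conjecture for arbitrary totally $\Delta$-modular matrices remains open.

### 1.3 Congruence constraints

The problem in Theorem 2 has been studied because it captures strictly $\Delta$-modular programs [17]. It was solved for $|\Gamma|=2$ in [2]. Randomized feasibility algorithms were given for $|\Gamma|=3$ in [18] and for $|\Gamma|=4$ in [17]. Those papers handle network matrices by a randomized algorithm for exact matching. For optimization over the transposes of network matrices, they rely on Nägele, Sudakov, and Zenklusen [19], whose method requires a prime power modulus. Our modulus is highly composite and our costs are encoded in binary, so we need new arguments for both kinds of matrices.

Several of our tools have earlier sources.

- Fixing a few elements and then minimizing without the congruence is the approach of [19].
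- Summarizing the part behind a small separation by the labels it can realize is a device of [2] and, for paths in group-labeled graphs, of [12].
- The decomposition tree follows Dinitz and Kortsarz [5].
- The partition step in Proposition 7 is a form of integer decomposition after dilation, as used for block-structured programs in [14, 15].
- Cutting balls at a random radius is familiar from directed low-diameter decompositions [3].

### 1.4 Organization

Section 2 fixes the terminology and recalls the decomposition of TU matrices. Section 3 proves the polyhedral statement and states the two structure theorems. Assuming these, Section 4 gives the algorithm and proves Theorems 1 and 2. The structure theorems are proved in Section 5.

## 2 Preliminaries

### 2.1 Terms and notations

A sum of vectors is *conformal* if no two summands have opposite signs in any coordinate. A *circuit* of a TU matrix is a nonzero $\{0,\pm1\}$-vector of minimal support in its kernel. Every integer kernel vector is a conformal sum of circuits. If $x$ and $x'$ lie in a box and $x-x'$ is a conformal sum, then $x'$ plus any subsum lies in the box.

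A *trail* in a digraph is a directed walk without repeated arcs. A *cut* is a pair $(U,\overline U)$ of complementary vertex sets, called its *sides*. Its *order* is the number of arcs leaving $U$. A *circulation* in $G$ is an arc set $y$ with equal in-degree and out-degree at each vertex. Let $G_y$ be obtained from $G$ by reversing the arcs of $y$. Every cut has the same order in $G$ and $G_y$. To *flip* a circulation of $G_y$ is to take its symmetric difference with $y$, which gives another circulation in $G$.

### 2.2 Assumptions

Constants, including those hidden in $O(\cdot)$, depend only on the parameters declared fixed. To *guess* an object is to try its polynomially many possible values and keep the best feasible outcome. In Theorem 1 we round one basic solution of the relaxation, and we count rounding as an arithmetic operation.

### 2.3 Zero sums

Any $|\Gamma|$ elements of $\Gamma$ have a nonempty subsequence with sum zero. We also need a nonlinear version of this fact.

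**Lemma 3.** *For every $\Gamma$ and $d$ there is $n$ with the following property. If $\varphi\colon\{0,1\}^n\to\Gamma$ is a sum of functions that each depend on at most $d$ coordinates, then $\varphi(x)=\varphi(0)$ for some $x\ne0$.*

*Proof.* Write $\varphi(1_I)-\varphi(0)=\sum a_J$, where the sum is over $J\subseteq I$ with $1\le|J|\le d$. By Ramsey's theorem, there is a set $I$ of size $|\Gamma|\,d!$ on which $a_J$ depends only on $|J|$. Each $\binom{|I|}{j}$ with $1\le j\le d$ is divisible by $|\Gamma|$. ∎

### 2.4 Regular lists

A list of rational vectors is *regular* if its coordinate matrix, with respect to a basis chosen from the list, is TU. We compare lists up to the signs of their members. A regular list is *graphic* if its linear dependencies are the conservative flows of a digraph. It is *cographic* if they are the potential differences of a connected digraph. A *joint* is the empty set, a single nonzero vector, or three vectors of rank two with sum zero.

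We use Seymour's theorem in the following form. Part (a) says that 1-, 2-, and 3-sums preserve total unimodularity.

**Theorem 4** (Seymour [23]; see [22, Chapters 19 and 20] and [25] for the signed and algorithmic versions).

(a) *If two regular lists contain a joint $T$ and their spans meet in $\operatorname{span}T$, then their union is regular.*

(b) *Let $N$ be a regular list without zero or parallel vectors. In polynomial time, one can either recognize $N$ as graphic or cographic (with its digraph) or as a representation of $R_{10}$, or find a partition $N=N_1\cup N_2$ and a joint $T$ as follows: $\operatorname{span}N_1\cap\operatorname{span}N_2=\operatorname{span}T$, and both $N_i\cup T$ are regular and have smaller rank than $N$.*

**Lemma 5.** *For a TU matrix, one can construct in polynomial time a tree whose nodes carry regular lists and whose edges carry joints, with one leaf for each column, such that:*

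1. *The joint of an edge is contained in the lists at both its ends.*
2. *For each edge, the union of the lists on either side is regular, and the spans of the two unions meet in the span of the joint.*
3. *Each list is graphic, represents $R_{10}$, or is cographic with a loopless digraph in which every three-element joint is the star of a vertex.*
4. *At a nongraphic node, the nonempty joints of the incident edges are distinct.*

*Proof.* Start with one node that carries a representative of each parallel class of nonzero columns, and attach the leaves to it. Split nodes by Theorem 4(b), discarding parallel copies. In a nongraphic cographic list, also split off any loop of the digraph, with the empty joint.

Now let $T$ be a three-element joint of such a list that is not a star. It is a bond whose shores $V_1,V_2$ have at least two vertices each. The arcs meeting $V_1$ and the arcs meeting $V_2$ give two lists whose spans meet in $\operatorname{span}T$. The underlying graph is 3-edge-connected, so both lists have rank at least three, and hence both have smaller rank than the whole. We split the node accordingly. In every split the ranks decrease and their sum grows by at most two, so the number of splits is linear.

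In a split with new joint $T$, each old joint lies in one of the two new lists. Indeed, suppose two of its three vectors lie in $N_1$. The third is then in $\operatorname{span}N_1$. If it belongs to $N_2$, it lies in $\operatorname{span}T$, and so it is in $T$ by regularity. We attach the old edge to a list containing its joint. This preserves property 1 and the condition on spans, and Theorem 4(a) gives the regularity of the unions.

Finally, if several edges at a nongraphic node carry the same joint, we connect them to that node through one new node whose list is the joint. ∎

For a vector $x$ indexed by a list $(a_e)_{e\in E}$, its *boundary* is $\partial x=\sum_e x_ea_e$.

**Lemma 6.** *Let $T$ be a nonempty joint with $E\cup T$ regular, and let $z\in\mathbb Z^E$ satisfy $\partial z\in\operatorname{span}T$. Write $\partial z=\alpha t-\beta t'$ with $t,t'\in T$ and $\alpha,\beta\ge0$, where $t\neq t'$ unless $\alpha\beta=0$. Then $\alpha$ and $\beta$ are integers. Moreover, $z$ is a conformal sum of $\alpha$ integer vectors with boundary $t$, $\beta$ integer vectors with boundary $-t'$, and circuits.*

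*Proof.* For $|T|=3$, such an expression is obtained from any expression by subtracting the median coefficient. Integrality follows from regularity. Extend $z$ by $-\alpha$ on $t$ and $\beta$ on $t'$, and decompose it conformally into circuits. It suffices to show that no circuit uses both $t$ and $t'$.

Otherwise $t-t'=\sum_{e\in I}\pm a_e$, where $I\cup\{t\}$ is independent. Let $t''$ be the third member of $T$. Then $2t+t''=\sum_{e\in I}\pm a_e$ is a minimal dependency with coefficients of different absolute values. This contradicts regularity. ∎

## 3 Structure of Optimal Solutions

### 3.1 Equations and congruences

**Proposition 7.** *For all $k,\Delta\ge1$ there is an integer $q$ with the following property. Let $X=\{x\in\mathbb Z^n: Ax=b,\ l\le x\le u\}$, where $A$ is TU. Let $d\in\mathbb Z^k$, and let $W\in\mathbb Z^{k\times n}$ satisfy $\|Wz\|_\infty\le\Delta$ for every circuit $z$ of $A$. Put $X_q=\{x\in X: Wx\equiv d \pmod q\}$. Then*
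$$\operatorname{conv}(X_q)\cap\{x:Wx=d\}=\operatorname{conv}\{x\in X:Wx=d\}.$$

*Proof.* Call $Wz$ the *type* of a circuit $z$. Let $B$ be the matrix whose columns are the $\kappa=(2\Delta+1)^k$ possible types. Let $\delta$ be the least common multiple of its nonzero subdeterminants. Put
$$R=(k+1)!\,(\kappa\Delta)^k,\qquad q=\delta(\kappa+1)R!.$$
Let $\bar x$ belong to the left-hand side, and let $c$ be arbitrary. It suffices to find $x\in X$ with $Wx=d$ and $c^\top x\le c^\top\bar x$.

Write $\bar x=\sum\mu_ix_i$ with $x_i\in X_q$ and positive convex coefficients, so that $\sum\mu_i\|x_i\|_2^2$ is minimum. Suppose a conformal decomposition of $x_i-x_j$ has more than $q$ circuits of one type, and let $z$ be the sum of $q$ of them. Then $x_i-z$ and $x_j+z$ are in $X_q$, and moving weight from $x_i,x_j$ to them decreases the minimized sum. So this does not occur, and $v_i=(Wx_i-d)/q$ satisfies $\|v_i\|_\infty\le\kappa\Delta$.

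Now minimize $\sum\mu_ic^\top x_i$ over all convex coefficients with $\sum\mu_iv_i=0$. A basic optimum has a common denominator $K\le R$. Allowing repetitions, we obtain $x_1,\dots,x_K\in X_q$ whose average satisfies $Wx=d$ and costs at most $c^\top\bar x$.

We construct $y_j\in X$ such that $Wy_j$ is the average of $Wx_1,\dots,Wx_j$ and $y_j$ costs at most the average of $x_1,\dots,x_j$. Then $y_K$ is the desired point. Let $y_1=x_1$. For $j\ge2$, we have
$$W(x_j-y_{j-1})=t\delta v,\qquad\text{where } t=(\kappa+1)R!/(j-1)\text{ and } v\in\mathbb Z^k.$$
Note that $t/j$ is an integer and is at least $\kappa+1$.

Decompose $x_j-y_{j-1}$ conformally into circuits, and let $\nu$ count them by type. Then $\nu/t$ lies in the polyhedron $\{\xi\ge0:B\xi=\delta v\}$, whose vertices are integral. By Carathéodory's theorem, $\nu\ge\sum\alpha_i\xi_i$ for at most $\kappa+1$ vertices $\xi_i$ and nonnegative $\alpha_i$ with sum $t$. Since $\sum\lfloor\alpha_i\rfloor\ge(j-1)t/j$, we can form $j-1$ disjoint groups of circuits, each of total type $t\delta v/j$. The remaining circuits form one more such group. Adding the cheapest of these $j$ groups to $y_{j-1}$ gives $y_j$. ∎

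### 3.2 Cographic parts

**Definition 8.** A *state system* consists of a finite set $V$ and finitely many *sites*. Each site $\sigma$ has a set $V_\sigma\subseteq V$ of at most three *terminals* and a finite set of *states*. Each state has a *pattern* $p\subseteq V_\sigma$, a real cost, and a label in $\Gamma$. We require the following *exchange property*: for any two states of a site with patterns $p$ and $p'$, the site has two states with patterns $p\cap p'$ and $p\cup p'$ that have the same total cost and the same total label.

A *configuration* on $S\subseteq V$ chooses a state with pattern $S\cap V_\sigma$ at each site. Its cost and label are the sums over the sites. Let $f(S)$ be the minimum cost of a configuration on $S$, or $\infty$ if there is none. We assume that the cheapest state of each pattern is unique, and we write $g(S)$ for the label of the cheapest configuration. We also assume that the finite values of $f$ are distinct, and that $f(\emptyset)=0$ and $g(\emptyset)=0$.

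**Theorem 9.** *Suppose that no configuration has label $0$ and negative cost. Then there is a set $C\subseteq V$, of size bounded in terms of $\Gamma$, such that $f(S)\ge0$ for every $S\subseteq V\setminus C$.*

### 3.3 Graphic parts

**Definition 10.** An *$m$-bounded site network* consists of a finite set $V$ and finitely many sites, each with two or three terminals in $V$. A *pattern* of a site $s$ is an integer vector supported on its terminals, with sum zero and entries in $[-m,m]$. It has a cost $f_s(p)\in\mathbb Z\cup\{\infty\}$ and a label $g_s(p)\in\Gamma$. We require the following.

- **(N1)** $f_s(0)=0$, $g_s(0)=0$, and $f_s(p)>0$ for $p\ne0$.
- **(N2)** If $p$ lies in the smallest box containing $0,p_1,\dots,p_j$, then $f_s(p)\le\sum_if_s(p_i)$.
- **(N3)** If $p(v)>0>p(u)$ and $\rho=1_v-1_u$, then $f_s(p)\ge f_s(p-\rho)+f_s(\rho)$.

A *solution* chooses a pattern of finite cost at each site so that the patterns sum to zero and the labels sum to a prescribed element.

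We associate a digraph $D$ on $V$ with the network. For each site $s$ and each ordered pair $u,v$ of its terminals with $f_s(1_v-1_u)<\infty$, it has $m$ parallel arcs $uv$ of length $\ell(uv)=f_s(1_v-1_u)$.

Let $p^*$ be an optimal solution. Each $p^*_s$ is a conformal sum of at most $m$ vectors $1_v-1_u$, in a unique way. The corresponding arcs form a circulation $H$ in $D$. When $H$ is connected, we regard it as a closed trail with a fixed start. A *position* is an occurrence of a vertex on this trail, and we identify it with its distance from the start along $H$.

**Theorem 11.** *For all $\Gamma$ and $m$ there are integers $M,R,L\ge2$ with the following property. If $H$ is connected and $r>0$, then there are no subtrails $J_1,\dots,J_R$, in this order along $H$, such that:*

1. *Consecutive subtrails are separated by gaps of length at least $Lr$.*
2. *For all $i\ne j$, there is a probability distribution on walks in $D$ from $J_i$ to $J_j$ of length at most $4r$, under which each arc is traversed at most $4/M$ times in expectation.*

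Theorems 9 and 11 are proved in Section 5.

## 4 Algorithm

### 4.1 Algorithm description

We first describe the algorithm for site networks. It works with a polynomial family of vertex sets, which we call regions. Put $K=7MR$, with the constants of Theorem 11.

For an arc set $F$, let $d_F$ be the distance in the digraph obtained from $D$ by reversing the arcs of $F$ and giving them length zero. Take a sequence of fewer than $2K$ triples $(u_i,u_i',z_i)$ of vertices. Start with $F=\emptyset$, and successively augment $F$ along a $d_F$-shortest path from $u_i$ to $z_i$. After each augmentation, discard cycles and decompose $F$ into paths. All choices are made by a fixed rule. Construct $F'$ in the same way, augmenting from $z_i$ to $u'_i$. A *region* is $V$ itself or a set
$$\{v: d_F(S,v)\le\theta,\ d_{F'}(v,S')\le\theta\},\qquad\text{where } |S|,|S'|\le2K.$$

A *local solution* for a region $B$ chooses patterns of finite cost that sum to zero at each vertex of $B$, where every nonzero pattern has its support meeting $B$. A site *crosses* $B$ if its support meets both $B$ and $V\setminus B$. The *type* of a local solution consists of $B$, the crossing sites with their patterns, and the total label. For any choice $p$ of patterns, let $p|B$ be obtained by zeroing the patterns whose supports miss $B$.

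The constants $K_1$ and $K_2$ below are determined in Section 4.2.

**SolveNetwork**

**Input:** A site network whose optimum is unique and has connected $H$.

**Step 0.** Create an empty table, indexed by the types with at most $K_1$ crossing sites.

**Step 1.** Consider every choice of at most $K_2$ stored local solutions and at most $K_2$ single patterns. If their nonzero patterns are consistent, let $p$ be their union. For each region $B$, store $p|B$ if it is a local solution that fills or improves an entry.

**Step 2.** Repeat Step 1 another $\lceil\log_{100}(1+\ell(D))\rceil$ times. Return the entry for $V$ with the prescribed label.

We next describe the algorithm for Theorem 2. Put $m=|\Gamma|$.

**SolveCongruence**

**Input:** An instance of the problem in Theorem 2.

**Step 0.** Transform the instance so that $b=0$, $l=0$, $u\le m$, $c>0$, and distinct integer vectors in the box have distinct costs.

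**Step 1.** Build the tree of Lemma 5, and root it at a node that is not the leaf of a column. For a tree edge $s$ with joint $T_s$, an *$s$-vector* is an integer vector on the columns below $s$ that lies in the box and whose boundary is a sum of at most $m$ members of $\pm T_s$. For each such boundary $p$, find the cheapest $s$-vector by linear programming. Let $f_s(p)$ and $g_s(p)$ be its cost and label.

**Step 2.** From the leaves upward, store at most one $s$-vector for each edge $s$, boundary, and label. At a leaf, use enumeration. At any other node, guess fewer than $m$ child edges and a stored vector for each of them. On every other child edge, allow only the cheapest vector of each boundary. Solve the resulting *node problem* as described in Section 4.3.

**Step 3.** Treat the root in the same way, with boundary $0$ and label $g^*$. Return the vector obtained, or report infeasibility if there is none.

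### 4.2 Correctness of SolveNetwork

For $Y\subseteq V$ and $r>0$, an *$r$-fan* of size $k$ at $Y$ consists of:

- $k$ positions at mutual distance at least $Lr$;
- $k$ arc-disjoint paths from $Y$ to these positions, each of length at most $r$;
- $k$ arc-disjoint paths from these positions to $Y$, each of length at most $r$.

Let $\tau_r(Y)$ be the maximum size of an $r$-fan at $Y$. For a subtrail $Y$ we use its vertex set. An *$r$-window* is a region $B$ such that $\tau_r(B)\le K_1$ and at most $K_1$ arcs of $H$ have exactly one end in $B$.

**Lemma 12.** *For a suitable constant $K_1$, every subtrail $Y$ of length at most $r/16$ with $\tau_r(Y)<K$ is contained in an $(r/100)$-window.*

*Proof.* We construct $F$ and $F'$ as follows. Suppose some position $z$ is at distance at least $Lr$ from all positions chosen so far, and that $d_F(Y,z)\le r/4$ and $d_{F'}(z,Y)\le r/4$. Then we choose $z$ and augment both flows.

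After $t$ steps, each flow has length at most $tr/4$, so at most $t/4$ of its paths are longer than $r$. Hence $\tau_r(Y)\ge t/2$, and the process stops with $t<2K$.

Let $S$ consist of the first vertex of $Y$ and, for each path of $F$, its last vertex in $Y$. Then $d_F(S,v)\le r/16$ for every $v\in Y$. Indeed, consider the last arc of $F$ before $v$ on $Y$. Its head is at distance zero from $S$, and we can follow $Y$ from there. If there is no such arc, we follow $Y$ from its start. Define $S'$ symmetrically, and put
$$O(\theta)=\{v:d_F(S,v)\le\theta\},\qquad I(\theta)=\{v:d_{F'}(v,S')\le\theta\}.$$

No arc of $F$ enters $O(\theta)$, so at most $t$ arcs of $F$ leave it. Any other arc $e$ leaves $O(\theta)$ only for $\theta$ in an interval of length at most $\ell(e)$. Symmetric statements hold for the arcs entering $I(\theta)$.

Since the process has stopped, all positions in $O(r/4)\cap I(r/4)$ lie in $t$ subtrails of length at most $2Lr$ each. By averaging, for some $\theta\in[r/16,r/8]$, only $O(Lt)$ arcs of these subtrails leave $O(\theta)$ or enter $I(\theta)$. Along a subtrail, entries and exits alternate. Hence only $O(Lt)$ arcs of $H$ have exactly one end in $B=O(\theta)\cap I(\theta)$. This region contains $Y$.

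Finally, consider an $(r/100)$-fan of size $k$ at $B$. A path that ends outside $O(r/4)$ leaves $O(\theta')$ for every $\theta'\in[r/8,r/4]$. Averaging over $\theta'$ shows that at most $t+0.08k$ outgoing paths do so. The same bound applies to incoming paths that start outside $I(r/4)$. The remaining positions lie in our $t$ subtrails, so there are at most $201t$ of them. Thus $0.84k\le203t$. ∎

**Lemma 13.** *Let $Y$ be a subtrail of length at most $r$ with $\tau_r(Y)\le K_1$. Then $O(1)$ arcs can be deleted from $Y$ so that every remaining nontrivial subtrail has $\tau_r<K$.*

*Proof.* Repeatedly cut off the shortest nontrivial initial part with $\tau_r\ge K$, and delete its last arc. It suffices to bound the number of the resulting parts $Y_1,Y_2,\dots$.

Suppose there are very many. At $Y_i$, take a fan with positions $z_{i,1}<\dots<z_{i,K}$, outgoing paths $O_{i,a}$, and incoming paths $I_{i,a}$. By Ramsey's theorem, we may keep more than $\max(K_1,4MR)$ parts so that the following data are the same for all $i<j$:

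- the order relation between $z_{i,a}$ and $z_{j,a'}$, for all $a$ and $a'$;
- whether $O_{i,a}$ and $O_{j,a}$ share an arc, and whether $I_{i,a}$ and $I_{j,a}$ share an arc, for all $a$.

Call the pair $(a,a+1)$ *separated* if $z_{j,a}<z_{i,a+1}$ for all $i,j$. In each of the following cases we contradict Theorem 11.

**Case 1. Any $2M$ consecutive indices contain a separated pair.**

Choose $R$ groups of $M$ consecutive indices, omitting $4M+2$ indices between successive groups. For each group, take the shortest subtrail that contains all $z_{i,a}$ with $a$ in the group. Two disjoint separated pairs lie between successive groups, so the gaps have length at least $Lr$.

To travel from one group to another, choose $a$ and $a'$ uniformly in the two groups, and choose $i$ uniformly in $\{1,3,\dots,2M-1\}$. Follow $I_{i,a}$, then $Y$, and then $O_{i+1,a'}$. Each of the three portions uses a given arc with probability at most $1/M$.

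**Case 2. Some $2M$ consecutive indices contain no separated pair.**

For an unseparated pair, $z_{j,a}\ge z_{i,a+1}$ holds either for all $i<j$ or for all $i>j$. In the first case, both sequences $(z_{i,a})_i$ and $(z_{i,a+1})_i$ increase in steps of at least $Lr$. In the second case, both decrease in such steps. So the same alternative holds for all our pairs. We treat the first; the second only reverses the order of the subtrails below. We then have $z_{i+2M,a'}\ge z_{i,a}$ for all our indices $a,a'$.

Fix one of these indices $a$. Since $\tau_r(Y)\le K_1$, either the paths $O_{i,a}$ pairwise share an arc or the paths $I_{i,a}$ do. Choose $M$ indices with the same outcome. Choose $R$ blocks of $2M$ consecutive parts, omitting $2M$ parts between successive blocks. The positions of the blocks with these indices lie in $R$ subtrails with gaps of length at least $Lr$.

To travel from one block to another, choose $a$ uniformly among the $M$ indices.

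- Suppose the outgoing paths meet. Choose one of $M$ disjoint pairs $(i,i+1)$ in the first block uniformly, and any $j$ in the second. Follow $I_{i,a}$, $Y$, and $O_{i+1,a}$, and switch to $O_{j,a}$ where they meet.
- Suppose the incoming paths meet. Choose any $i$ in the first block, and a pair $(j,j+1)$ in the second in the same way. Follow $I_{i,a}$, switch to $I_{j,a}$, and continue along $Y$ and $O_{j+1,a}$.

Each of the four portions has length at most $r$ and uses a given arc with probability at most $1/M$. ∎

**Proposition 14.** *Fix $\Gamma$ and $m$. If an $m$-bounded site network has a unique optimal solution, then it can be found in polynomial time. This remains true if the patterns of a fixed number of sites are prescribed.*

*Proof.* To prescribe $p\ne0$ at a site, give that site the cost $\|\cdot\|_1$ on the smallest box containing $0$ and $p$, and $\infty$ elsewhere. Add to $\Gamma$ a factor $\mathbb Z_2$ that records whether this site has pattern $p$.

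The circulation $H$ has fewer than $|\Gamma|$ components, since otherwise some of them have total label zero and can be removed. If there are several, we guess one vertex in each and join these vertices in a cycle by new sites with prescribed patterns. So we may assume that $H$ is connected, and we run SolveNetwork, which takes polynomial time.

For every $B$, the restriction $p^*|B$ is the unique cheapest local solution of its type. To see this, note that any two nonzero patterns of one site have intersecting supports. Hence any other local solution of that type can be substituted for $p^*|B$ in $p^*$.

We show by induction that after $j$ rounds, $p^*|B$ is stored for every $r$-window $B$ with $r=100^{j-1}$. Fans with trivial paths show that the positions in $B$ lie in at most $K_1$ subtrails of length at most $2Lr$. Hence, apart from $O(1)$ arcs, the arcs of $H$ meeting $B$ form $O(1)$ subtrails inside $B$, each of length at most $r/16$. For $j=1$ these subtrails are trivial. For $j>1$, Lemmas 13 and 12 cover them, again apart from $O(1)$ arcs, by $O(1)$ many $(r/100)$-windows. So Step 1 produces $p^*|B$ if $K_2$ is large enough.

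Since $V$ is an $r$-window when $r\ge\ell(H)$, the algorithm returns $p^*$. ∎

### 4.3 Correctness of SolveCongruence (proof of Theorem 2)

We begin with Step 0. If the linear relaxation without the group constraint is infeasible, we are done. Otherwise, let $x^0$ be an integral optimum of it. For any feasible $x$, decompose $x-x^0$ conformally into circuits. Each of them has nonnegative cost. Removing subfamilies of total label zero shows that some optimum differs from $x^0$ by fewer than $m$ circuits.

We therefore replace each variable by its increase and its decrease from $x^0$, each bounded by $m$ and by the original box, and we delete the variables whose bound is zero. The reduced costs of the remaining variables are nonnegative. Multiply them by $(m+1)^{n+2}$, where $n$ is the new number of variables, and add $(m+1)^e$ to the $e$-th cost. This achieves Step 0.

Let $x^*$ be the unique optimum of the new instance. It is a conformal sum of fewer than $m$ circuits. Restricted to the columns below an edge $s$, each circuit has its boundary in $\{0\}\cup\pm T_s$. Otherwise, Lemma 6 applied on both sides of $s$ would give a nonzero kernel vector of smaller support. Thus the restriction $x^*_s$ is an $s$-vector, and it is the unique cheapest one with its boundary and label.

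We show by induction that $x_s^*$ is stored. On fewer than $m$ child edges does $x^*$ differ from the cheapest vector of its boundary. Otherwise we could replace some of these restrictions, lowering the cost and keeping the label. So for the correct guess, $x_s^*$ is the unique optimum of the node problem.

In that problem, the incident edges are the sites. Their boundaries must sum to zero, where the parent edge contributes the negative of the required boundary. The boundaries of the parent edge and of the guessed edges are prescribed. Sites with empty joints are constant and can be ignored.

**The node represents $R_{10}$.** This matroid has no triangle, so there are at most ten sites, and we enumerate their boundaries.

**The node is graphic.** Identify its vectors with the vectors $1_v-1_u$ of its digraph. Boundaries then become patterns, and (N1) is clear. Lemma 6 applied to a cheapest vector gives (N3).

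For (N2), take cheapest vectors for $p_1,\dots,p_j$, and consider all $s$-vectors below their coordinatewise maximum. By Lemma 6, the patterns of these vectors satisfy the exchange axiom of an M-convex set. Such a set consists of the integer points of a base polyhedron [16], which on at most three coordinates is described by bounds on single coordinates. So the set contains $p$, and (N2) follows. Now Proposition 14 applies.

**The node is cographic.** Divide each arc of its digraph into three segments. Give the middle segment to the site whose joint is that arc, and each end segment to the site whose joint is the star at that end. Contract the segments that belong to no site. The boundaries sum to zero exactly when they arise from an integer potential $\pi$ on this digraph. The potential at the center of a star does not affect its boundary, so we omit the centers. Each site now depends on at most three vertices. Fix the potential of one root vertex at zero. Then $\pi$ is determined by the boundaries and has polynomial range.

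By Lemma 6, two $s$-vectors that belong to potentials $\pi$ and $\pi'$ can be exchanged for two $s$-vectors with the same sum that belong to $\min(\pi,\pi')$ and $\max(\pi,\pi')$. Hence the minimum cost $f(\pi)$ is submodular. It is also invariant under adding a constant to $\pi$, so its domain is described by difference constraints [16]. We can therefore minimize $f$ in polynomial time with any given coordinates fixed, by submodular minimization over a ring family [9].

Let $\pi^*$ correspond to $x^*$. Consider the potentials $\pi^*+1_S$ with $S$ avoiding the root. Take the $s$-vectors as states, allowing only the vector given by $x^*$ at a prescribed site, and measure costs and labels relative to $x^*$. This is a state system, and it satisfies the hypothesis of Theorem 9 because $x^*$ is optimal. The same holds for the potentials $\pi^*-1_S$. We obtain a set $C$ of bounded size, containing the root, such that $f(\pi^*\pm1_S)\ge f(\pi^*)$ whenever $S\cap C=\emptyset$.

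Submodularity and invariance give
$$f(\pi)-f(\pi^*)\ge\sum_{j\in\mathbb Z}\bigl(f(\pi^*+1_{\{\pi-\pi^*\ge j\}})-f(\pi^*)\bigr).$$
If $\pi=\pi^*$ on $C$, then each level set avoids $C$ or contains it, so every term is nonnegative. Hence we find $\pi^*$ by guessing $C$ and the values on it and minimizing $f$. ∎

### 4.4 Proof of Theorem 1

Solve the relaxation by Tardos's algorithm [24]. If it is infeasible, so is (IP). If it is unbounded, it suffices to decide feasibility, which we do with $c=0$.

By the proximity theorem of Cook, Gerards, Schrijver, and Tardos [4], we may restrict $x$ to $\ell_\infty$-distance $n\Delta$ from the optimum of the relaxation. Translate by the rounded optimum, and drop the inequalities that hold on the whole box. All right-hand sides are now polynomially bounded. By the theorem of Frank and Tardos [8], we may replace $c$ by an objective of polynomial encoding length with the same minimizers. So a polynomial algorithm for the remaining instance suffices.

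Find the exceptional rows and columns by enumeration and testing total unimodularity [22]. Guess the values of the exceptional variables, and then the value of each exceptional row. Add slack variables to the other rows. We obtain a bounded system $Ax=b$, $Wx=d$, where $A$ is TU and $W$ has at most $k$ rows. By Cramer's rule, for every circuit $z$ of $A$, each entry of $Wz$ is zero or, up to sign, a subdeterminant of $A_0$. Thus Proposition 7 applies.

Theorem 2 with $\Gamma=\mathbb Z_q^k$ lets us optimize over $\operatorname{conv}(X_q)$. By the equivalence of optimization and separation [9], we can find in polynomial time an optimal vertex of $\operatorname{conv}(X_q)\cap\{Wx=d\}$, or conclude that this polytope is empty. By Proposition 7, such a vertex is an optimal integer solution. ∎

## 5 Proofs of the Structure Theorems

### 5.1 Proof sketch

For Theorem 9, we exclude elements one at a time and follow the cheapest remaining set. One exclusion reduces its gain by a constant factor, but this alone does not bound the number of exclusions. We therefore pass directly to the smallest gain at which there are still many independent ways to change the label. A bounded number of exclusions keeps all these ways available to every remaining set. Some of them may be expensive for a given set, but then others offer comparable savings and pay for them.

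For Theorem 11, suppose that distant parts of $H$ are joined by many short walks. We regard these walks as free and remove as much of $H$ as we can without changing the label. A rerouting lemma, proved with the directed grid theorem, removes one more arc whenever the remaining arcs are highly connected. We arrange that they stay highly connected until the saving exceeds the length of the walks.

### 5.2 Proof of Theorem 9

By the exchange property, $f$ is submodular. The *context* of a set $C$ is the cheapest set $N$ that avoids $C$. Its *gain* is $\beta=-f(N)$. To *pin* an element is to add it to $C$. By submodularity, this can only shrink the context. We must reach gain zero with $O(1)$ pins.

Fix a context $N$. The *excess* of a configuration on a subset of $N$ is its cost minus $f(N)$. Write $e(S)=f(S)-f(N)$. Excesses are nonnegative, so both $e(S\cap S')$ and $e(S\cup S')$ are at most $e(S)+e(S')$.

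For $v\in N$, let $N_v$ be the context after pinning $v$. Write $u\preceq v$ if $u\in N\setminus N_v$. In that case $N_v\subseteq N_u$, so $\preceq$ is a preorder on $N$. We refer to its equivalence classes as *classes*. Let $\mathcal K(N)$ consist of the sets $N\setminus I$, where $I$ is a down-set. If $I$ is generated by $v_1,\dots,v_j$, then
$$e(N\setminus I)\le\sum_i e(N_{v_i})\le j\beta.\tag{1}$$
Every context $N'\subseteq N$ belongs to $\mathcal K(N)$, and $\mathcal K(N')\subseteq\mathcal K(N)$.

**Claim 15.** *If $\beta>0$, then some pin reduces the gain by a constant factor.*

*Proof.* Take a minimal down-set $I$ with $g(N\setminus I)=0$; the set $I=N$ shows that one exists. By Lemma 3, it has $O(1)$ maximal classes. By hypothesis, $e(N\setminus I)\ge\beta$. So by (1), some $v$ has $e(N_v)=\Omega(\beta)$. ∎

#### 5.2.1 Stages and markers

Let $\Lambda$ be a subgroup of $\Gamma$. Call a site *curved* if the label of its cheapest state, taken modulo $\Lambda$, is not a modular function on $\mathcal K(N)$. We define the *stage* of $\Lambda$ as follows.

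- If some site is curved, the stage is the maximum of $|V_\sigma\cap N|$ over the curved sites. It is 2 or 3.
- Otherwise, each class has a value in $\Gamma/\Lambda$ such that $g(S)$ modulo $\Lambda$ is the sum of the values of the classes in $S$, for all $S\in\mathcal K(N)$. The stage is 1 if some class has a nonzero value, and 0 otherwise.

Pinning never increases a stage. If all stages are 0, then $g(N)=0$ and hence $\beta=0$. So it suffices to lower some stage with $O(1)$ pins.

We now give *markers* to each subgroup of positive stage. In stage 1, they are the classes of nonzero value. In stages 2 and 3, there is one marker for each curved site $\sigma$, defined as follows.

Describe the pattern of $N\setminus I$ at $\sigma$ by the set $p=I\cap V_\sigma$. Call $p$ *$j$-loose* if one of its states costs at most $6j\beta$ more than the cheapest one and has a different label modulo $\Lambda$. There are at most eight patterns. So for some $j\le8$, the $j$-loose and $(j+1)$-loose patterns coincide, and we call them *loose*.

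By (1), each pattern is realized with excess at most $3\beta$. So an exchange of two states raises their total cost above the cheapest states by at most $6\beta$. Consequently, if neither $p\cap p'$ nor $p\cup p'$ is loose, then $p$ is not loose and the modular equation holds for $p,p'$. In particular, $\sigma$ has a loose pattern.

Let $p$ be a minimal loose pattern. Let $P$ be the set of terminals in $N\setminus p$ that are above every element of $p$. Then
$$\text{every pattern } \hat p\supseteq p\text{ with }\hat p\cap P=\emptyset\text{ is loose.}\tag{2}$$
To prove this, suppose $\hat p\ne p$, which implies $p\neq\emptyset$. Let $p'$ be the pattern of the down-set generated by $\hat p\setminus p$. One of $p$ and $\hat p\setminus p$ is a singleton, so $p\subseteq p'$ would put an element of $\hat p$ in $P$. Hence $p\cap p'$ is a proper subset of $p$ and is not loose. It follows that $p\cup p'=\hat p$ is loose.

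The marker of $\sigma$ is a new element, placed above $p$ and below $P$. Extending $\preceq$ transitively creates no new relation inside $N$. To *pin a marker* is to pin one element of its class or all terminals of its site.

Let $t$ be a large even constant, depending only on $\Gamma$. We select markers greedily. A subgroup of positive stage is *open* until $t$ of its markers have been selected. At each step, consider the markers of open subgroups that are not below a selected marker, and select a maximal one among them. The selected markers form an antichain.

Suppose an open subgroup runs out of available markers. Then we pin all selected markers. This removes all its classes of nonzero value, or at least one terminal of each of its curved sites, from the context. So its stage decreases.

If this never happens, we call $N$ *rich*. In that case, let $I$ be the set of elements of $N$ below the selected markers, and put $B=N\setminus I$. By (1) and (2), we have the following.

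- $e(B)=O(\beta)$.
- A class $A$ selected for $\Lambda$ is maximal in $I$. Hence $e(B\cup A)=O(\beta)$ and $g(B\cup A)-g(B)\notin\Lambda$.
- At a site selected for $\Lambda$, the pattern of $B$ is loose.

A selected class *touches* the sites that meet it. A selected site marker touches only its own site. Each site is touched by a number of markers that is bounded independently of $t$.

#### 5.2.2 Changing the label at one marker

Let $N$ be rich, and let $Z\subseteq V$ have finite cost. Put $Z'=Z\cup B$, and let $x_0$ be the cheapest configuration on $Z'$. A *move* of a selected marker is a configuration that agrees with $x_0$ on the sites the marker does not touch. Its set lies between $Z'$ and $Z'\cup A$ for a class $A$, and equals $Z'$ for a site marker. We measure the cost and label of a move relative to $x_0$. The *saving* $s_i\ge0$ of marker $i$ is the negative of the minimum cost of its moves.

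**Claim 16.** *For each marker $i$ selected for $\Lambda$, there are at most four elements, independent of $Z$, with the following property. If $Z$ avoids them, then $i$ has a move with label outside $\Lambda$ and cost at most $36s_i+O(\beta)$.*

*Proof.* For a site marker, take the terminals of the site. Then $Z'$ has the same loose pattern there as $B$.

Consider a class $A$, and read labels modulo $\Lambda$. Call a configuration *local* if its set lies between $B$ and $B\cup A$ and it uses cheapest states at the sites not meeting $A$. Let $\theta$ be the minimum excess of a local configuration in which some state has a different label from the cheapest state of its pattern. Put $\theta=\infty$ if there is none. Otherwise let $\sigma_0$ be such a site of a minimizer, and take its terminals.

Consider the sets $T$ with $B\subseteq T\subseteq B\cup A$ and $e(T)<\theta/18$. At each site, their patterns generate a lattice. Every member of this lattice is a union of at most three intersections of at most three generators. So it is realized with excess less than $\theta/2$. By exchange and the definition of $\theta$, the cheapest label is modular on this lattice. Hence there is an additive function $\mu$ on the subsets of $A$ such that $g(T)-\mu(T\cap A)$ is constant on these sets $T$.

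If $B$ and $B\cup A$ are among these sets, then $\mu(A)\ne0$. In that case, go through the sets in order of increasing excess. Starting with $A$, split the current part by the next set, and keep a piece on which $\mu$ is nonzero. As the fourth element, take some $v$ in the final part.

Now let $Z$ avoid the chosen elements, and put $h=s_i+e(B)+e(B\cup A)$. For $B\subseteq T\subseteq B\cup A$ of finite cost, exchange $x_0$ with the cheapest configuration on $T$. This gives a move on $Z'\cup T$ of cost at most $e(T)$, and a local configuration on $Z'\cap T$ of excess at most $e(T)+s_i$. In particular, $S=Z'\cap(B\cup A)$ satisfies $e(S)\le h$.

Suppose first that $\theta\le36h$, and let $T$ be the set of the minimizer defining $\theta$. The sets $Z'\cup T$ and $T$ have the same pattern at $\sigma_0$. So there are two moves on $Z'\cup T$ of cost at most $\theta$ with different labels, and one of them is as required.

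Suppose next that $\theta>36h$. Consider the integer span of the indicator vectors of the sets $T\cap A$ with $e(T)\le h$. For two such sets, either the intersection or the union again has excess at most $h$. Hence the span is closed under products. It contains $1_A$, and so it contains the indicator of every part of the partition that these sets generate.

The part containing $v$ is disjoint from $S$, and $\mu$ is nonzero on it. Therefore $\mu(T\setminus S)\ne0$ for some $T$ with $e(T)\le h$. In the exchange for this $T$, the local configuration has excess at most $2h<\theta/18$, so its label is $g(T\cap S)$. The move thus has label $\mu(T\setminus S)\neq0$ and cost at most $h$. ∎

#### 5.2.3 Combining moves

Let $N_0$ be the current context, and suppose its gain is positive. If $N_0$ is not rich, we can lower a stage. Otherwise, among the rich contexts $N\subseteq N_0$ with the same stages as $N_0$, choose one of minimum gain $\beta$. Starting from $N_0$, pin the elements given by Claim 16 for all selected markers of $N$. Let $Z$ be the resulting context.

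**Claim 17.** *The gain of $Z$ is $O(\beta)$.*

*Proof.* By submodularity, $f(Z')\le f(Z)+O(\beta)$. So it suffices to find a configuration with label zero and cost at most $f(Z')+O(\beta)$.

For each subgroup of positive stage, take its $t/2$ markers of smallest saving, with the moves of Claim 16. Let $s$ be the largest saving among all these markers. At least $t/2$ other markers have saving at least $s$. We call their cheapest moves *payments*.

Let $\Lambda^*$ be generated by the labels that occur at least $t/(2|\Gamma|)$ times among the moves from Claim 16. No subgroup of positive stage contains $\Lambda^*$, so $\Lambda^*$ has stage 0. Since $Z'\in\mathcal K(N_0)$, we have $g(Z')\in\Lambda^*$. Hence $-g(Z')$ is a sum of fewer than $|\Gamma|$ of the frequent labels.

Form a *group* from moves with these labels and $36|\Gamma|$ payments of equal label. Its total label is $-g(Z')$, and its total cost is at most $O(\beta)$. By taking $t$ large, we obtain as many groups on disjoint sets of markers as we wish.

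Merge the moves of a group one by one using exchange, always keeping the configuration on the union. At a site where one of the two configurations agrees with $x_0$, we leave the states as they are. The configurations on the intersections all have the set $Z'$. Call each of their states that differs from $x_0$ a *spare*. A spare has nonnegative cost relative to $x_0$ and lies at a site touched by the group. Relative to $x_0$, the merged configuration has the cost and label of the group minus those of its spares.

For each group, list fewer than $|\Gamma|$ of its spares that have the same total label as all its spares together. By the pigeonhole principle, keep many groups whose lists have the same sequence of labels. For $j=1,2,\dots$, choose the cheapest $j$-th spare among the remaining groups, and discard all groups touching its site.

Some group survives. Its merged configuration agrees with $x_0$ at the chosen sites, which are distinct, so we can insert the chosen spares there. They restore the missing label, and they cost no more than the group's own spares. This is the desired configuration. ∎

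By Claim 15, $O(1)$ further pins bring the gain below $\beta$. Then either a stage has decreased, or the context is not rich and $O(1)$ more pins decrease a stage. This completes the proof of Theorem 9. ∎

### 5.3 Useful lemmas for Theorem 11

We use two results on digraphs.

**Theorem 18** (Reed, Robertson, Seymour, and Thomas [20]). *For every $\nu$ there is $\eta$ such that every digraph has $\nu$ vertex-disjoint cycles or a set of at most $\eta$ vertices meeting all cycles.*

A vertex set is *well-linked* if any two of its subsets of equal size $j$ are joined, in each direction, by $j$ vertex-disjoint paths. A *cylindrical wall of order $w$* consists of disjoint cycles $C_1,\dots,C_w$ and disjoint paths $Q_1,\dots,Q_{2w}$ with the following properties. Each $C_i\cap Q_j$ is a nontrivial path, whose ends are called *nails*. Each cycle meets the paths in cyclic order. The path $Q_j$ meets $C_1,\dots,C_w$ in this order for odd $j$, and in the reverse order for even $j$.

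**Theorem 19** (Kawarabayashi and Kreutzer [10, Theorem 7.1], as stated in [11]). *For every $w$ there is $a$ with the following property. A digraph with a well-linked set $A$ of size $a$ contains a cylindrical wall of order $w$ in which any $w$ nails are joined to $A$, in each direction, by $w$ vertex-disjoint paths.*

**Lemma 20.** *Let $X$ and $Y$ be lists of at least $10n$ vertices each. Suppose that every cut of order less than $n$ has a side containing less than a fifth of $X$ and less than a fifth of $Y$. Then there are sublists $X'$ and $Y'$ of size $n$ that are matched by $n$ arc-disjoint paths from $X'$ to $Y'$, and also by $n$ arc-disjoint paths from $Y'$ to $X'$.*

*Proof.* Suppose we have both flows for some size $j<n$. Reversing one of them changes the order of a cut by at most $j$. So in each residual digraph, every cut of order zero has a side as in the hypothesis. Going through the strong components in topological order, we find one that contains more than three fifths of each list. The two components so obtained share an unused member of $X$ and an unused member of $Y$. We augment both flows between these members. ∎

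**Lemma 21** (Rerouting). *For all $\Gamma$ and $d$ there is $k$ with the following property. Let the label of a circulation in $G$ be a sum of $\Gamma$-valued functions, each depending on at most $d$ arcs. Let $y$ be a circulation, and let $P\subseteq y$ consist of at least $k$ arcs whose heads have in-degree and out-degree one. Suppose that every cut of order at most $k$ has a side that meets fewer than $|P|/20$ arcs of $P$. Then some circulation with the same label as $y$ omits an arc of $P$.*

*Proof.* Suppose not. Then no label-preserving flip contains an arc of $P$. Call the side in the hypothesis *small*. Let $\nu$ be given by Lemma 3, and let $\eta\geq 1$ be given by Theorem 18. Put $n=2\eta(4\nu^2+1)$ and $n_1=31n$. Choose $w$ large in terms of these numbers, take $a\ge w$ from Theorem 19, and put $k=2a$. We work in $G_y$, where each arc of $P$ is represented by its reverse and by its original head.

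**Step 1: A wall.** We choose a set $A\subseteq P$ of size $a$ greedily, as in the theory of tangles [21]. We maintain the following condition for every cut $(U,\overline U)$ of order at most $k$:

- If $U$ is small, the leaving arcs outside $A$ are at least as many as the arcs of $A$ with head in $U$.
- If $\overline U$ is small, they are at least as many as the arcs of $A$ with tail in $\overline U$.

A cut for which equality holds has order at most $|A|$. By submodularity, the small sides of such cuts of either kind are closed under union. So we can add any further arc of $P$ that meets neither of the two maximal such sides.

The set $A$ is well-linked in the line digraph. Indeed, let $S,T\subseteq A$ have equal size, and suppose a set $F$ of fewer than $|S|$ arcs meets all trails from $S$ to $T$. Let $U$ be the set of vertices reachable from the heads of $S\setminus F$ without using $F$. The condition gives $|S\setminus F|\le|F\setminus A|$ or $|T\setminus F|\le|F\setminus A|$, and both are impossible.

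Apply Theorem 19 to the line digraph. In $G_y$, the $C_i$ become arc-disjoint closed trails and the $Q_j$ become arc-disjoint trails. Let $Y$ list the heads of the first arcs of the $w$ subtrails $C_1\cap Q_{2j-1}$. The small side of a cut of order less than $n_1$ meets fewer than $n_1$ arcs of $A$. By the linkages of Theorem 19, it contains fewer than $2n_1$ members of $Y$.

By Lemma 3, we can flip a nonempty subfamily of the last $\nu$ trails $C_i$ without changing the label. We do so; the orders of cuts are unaffected. Let $\rho$ be the smallest flipped index. Then $C_\rho$ runs against $C_1,\dots,C_{\rho-1}$.

*Slice $j$* consists of the parts of $Q_{2j-1}$ and $Q_{2j}$ between $C_1$ and $C_\rho$, together with the parts of $C_1,\dots,C_\rho$ between the beginnings of their intersections with $Q_{2j-1}$ and $Q_{2j+1}$. Indices are cyclic. Within slices $j-2,\dots,j+2$, every vertex of slice $j$ can reach, and be reached from, each of $C_1,\dots,C_{\rho-1}$.

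**Step 2: Reserving a strip.** Apply Lemma 20 with $n_1$ to $Y$ and the original heads of $P$. We obtain a set $X_1$ of $n_1$ heads, with paths to and from $Y$. Starting from its end in $X_1$, truncate each path as soon as it has used arcs of more than $5n$ slices; a similar truncation is used in [11]. Call a slice *used* if it contains an arc of a resulting path, or if it supplies the end in $Y$ of an untruncated path. There are $O(nn_1)$ used slices. As $w$ is large, we can reserve $n_1$ consecutive slices at distance more than two from all of them.

For each reserved slice $j$, let $T_j$ be the part of $C_{\rho-2}$ from the beginning of its intersection with $Q_{2j-1}$ to the end of its intersection with $Q_{2j}$. The *strip* consists of the arcs of the reserved slices beyond $C_{\rho-2}$. For $i<j$, the part of the strip in slices $i,\dots,j$ contains a path from $T_i$ to $T_j$ along $C_{\rho-1}$, and a path from $T_j$ to $T_i$ along $C_\rho$.

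Obtain $G^*$ from the current residual digraph by deleting the strip and replacing each $T_j$ by a path of two arcs with a new middle vertex $t_j$.

Consider a cut of order less than $n$ in $G^*$. Call a side *dominant* if it contains all but fewer than $n$ of the trails $C_1,\dots,C_{\rho-3}$. At most one side is dominant, and a side that meets all these trails is dominant.

If a side contains more than $6n$ vertices of $X_1$, then it contains more than $5n$ of the paths above, all going in the same direction. So it meets more than $5n$ used slices. For one of these, the five surrounding slices contain no leaving arc. By Step 1, the side is dominant. A side containing more than $6n$ vertices $t_j$ is also dominant, because the trails $Q_{2j-1}$ and $Q_{2j}$ join $t_j$ to $C_1$ in both directions.

Hence Lemma 20 applies in $G^*$. It gives sets $X'\subseteq X_1$ and $Y'\subseteq\{t_j\}$ of size $n$, a system $\mathcal P$ of paths from $X'$ to $Y'$, and a system $\mathcal Q$ of paths back.

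**Step 3: Reducing the common arcs.** Allow any further label-preserving flip inside $G^*$. Choose the flip, and the two systems in the resulting residual digraph, so that $\mathcal P$ and $\mathcal Q$ have as few common arcs as possible.

The $2n$ paths concatenate into closed walks. Let $J$ be the digraph whose vertices are the arcs of these walks, with $e\to e'$ when $e'$ follows $e$ in one of the walks. Each cycle of $J$ contains a common arc or passes through $X'$.

Suppose $J$ has $\nu$ disjoint cycles. By Lemma 3, we can flip a nonempty union $Z$ of them without changing the label. Then $Z$ avoids $X'$, so it contains a common arc. Replace $\mathcal P$ by $\mathcal P\setminus Z$ together with the reverse of $Z\setminus\mathcal P$, and treat $\mathcal Q$ likewise. These are flows with the same ends, and their common arcs are $(\mathcal P\cap\mathcal Q)\setminus Z$. This contradicts our choice. By Theorem 18, a set $F$ of at most $\eta$ arcs meets all cycles of $J$.

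**Step 4: Closing the trails.** Cut the closed walks at $Y'$ into $n$ pieces, and discard the at most $2\eta$ pieces that meet $F$. At least $4\nu^2$ consecutive pieces remain. Since $J-F$ is acyclic, they form a trail.

By the Erdős–Szekeres theorem, this trail visits $2\nu$ vertices $t_j$ in monotone order of their indices. Pair these vertices consecutively. We obtain $\nu$ arc-disjoint subtrails, each passing through $X'$, whose intervals of indices are disjoint. Extend each subtrail over the whole of the two trails $T_j$ at its ends. Each $T_j$ occurs only once in the closed walks, so the subtrails remain arc-disjoint.

Now close each subtrail through its own part of the strip, trimming it inside its two end trails $T_j$ where the strip attaches. This gives $\nu$ arc-disjoint closed trails, each containing an arc of $P$. By Lemma 3, some nonempty subfamily can be flipped without changing the label, a contradiction. ∎

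### 5.4 Proof of Theorem 11

Let $k$ be given by Lemma 21 for $d=2m+6$. We choose $M$ large in terms of $k$ and $m$, then $t$ large, and then $L$ large. Put $R=M+2t+2$, and suppose that $J_1,\dots,J_R$ exist.

Call $J_1,\dots,J_M$ the *core intervals*. Call the $2t+1$ gaps after $J_{M+1}$ alternately *connectors* and *cells*, beginning and ending with a connector. There are $t$ cells.

**Routes.** We build two families of walks, called *routes*.

First, for each ordered pair of core intervals, scale the given distribution by $\lfloor M/4\rfloor$. By the integrality of minimum-cost flows, we obtain $\lfloor M/4\rfloor$ arc-disjoint paths between the two intervals, of total length at most $Mr$.

Second, send one unit from the core to the interval preceding each connector, averaging over the core intervals. Likewise, send one unit from the interval following each connector to the core. Round these two flows, with arc capacities $\lceil4(t+1)/M\rceil$ and with at most $\lceil(t+1)/M\rceil$ ends in each core interval. For each connector, join its two paths along $H$. This gives a route from the core through the connector and back.

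The paths obtained from flows have total length at most $\lambda=M^3r+8(t+1)r$.

**An auxiliary digraph.** Give each arc $e$ of a cell the weight $w(e)=\ell(e)/\ell(\text{cell})$, so that $\ell(e)\ge Lr\,w(e)$. At each site that has arcs in cells, *designate* one such arc of maximum weight. The designated arcs have total weight at least $t/m$.

Split each arc $uv$ of $H$, belonging to a site $s$, into two *links* $u\to s$ and $s\to v$. For each site $s$ and terminal $u$, fix a *standard* link $u\to s$. Take it from an undesignated arc of $H$ if possible. Otherwise take it from the designated arc if possible, and otherwise create a new link. Do the same for $s\to u$. A route uses standard links on its flow paths, and the links of $H$ on its portion along $H$.

Form a digraph $G$ from one cycle for $H$ and one path for each route. Identify copies of the same link, and identify the ends of each route with their positions on $H$. Make no other identifications. Call a link of a designated arc *paid* if no route uses it.

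A circulation $y$ in $G$ induces patterns that sum to zero, and each site's label depends on at most $2m+6$ links. By the choice of standard links, the pattern at $s$ lies in the smallest box containing $0$, $p_s^*$, and the vectors $1_v-1_u$ of the arcs of $s$ on flow paths. If $y$ uses no paid link of $s$, we may remove the designated arc from $p_s^*$ in this statement. By (N2) and (N3),
$$\operatorname{cost}(y)\le\operatorname{cost}(p^*)+\lambda-\sum_e\ell(e),\tag{3}$$
where $e$ ranges over the designated arcs none of whose paid links is in $y$.

Subdivide each paid link of a designated arc $e$ into *marked* arcs of total weight $w(e)$, followed by one unmarked arc. All marked arcs receive the same weight, which is the reciprocal of a sufficiently large integer. Each cell carries marked weight at most 2.

The *anchor* of a marked arc is the last vertex before it on $H$ that lies on a route. All vertices between the anchor and the arc have in-degree and out-degree one. So a circulation that contains the arc contains the whole path from its anchor.

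**Releasing some cells.** Write the routes one after another, fix one occurrence of each anchor, and sort the marked arcs by these occurrences. Cut the sorted list into *batches* of weight $8m$, leaving a remainder of smaller weight. Any $j$ batches meet at least $j$ cells. By Hall's theorem, we can choose a representative arc in each batch so that the representatives lie in distinct cells. We *release* these cells. There are at most $t/(4m)$ of them.

Among the circulations with the prescribed label, choose $y$ so that its set $P$ of marked arcs in unreleased cells is minimal. If $w(P)\le t/(4m)$, then the sum in (3) is at least $Lrt/(2m)$. For large $L$ this exceeds $\lambda$, contradicting the optimality of $p^*$. Hence $w(P)>t/(4m)$.

Let $G'$ be obtained from $G$ by deleting the paid links in unreleased cells that $y$ does not use. By the following claim, Lemma 21 applies to $G'$, $y$, and $P$. It contradicts the minimality of $P$, and so the claim completes the proof.

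**Claim 22.** *Every cut $(U,\overline U)$ of order at most $k$ in $G'$ has a side that meets fewer than $|P|/20$ arcs of $P$.*

*Proof.* Let $\kappa$ bound both the number of traversals of any arc by routes and the number of route ends in any core interval. Each standard link represents at most $2m$ arcs of $D$, so we can take $\kappa=O(mt/M+mM^3)$ with an absolute constant.

No core interval can lie inside $U$ while another lies inside $\overline U$, since the routes between them would use at least $\lfloor M/4\rfloor/(2m)>k$ leaving arcs. For all but $2k$ indices $i<M$, the part of $H$ from the start of $J_i$ to the end of $J_{i+1}$ has no leaving arc. For such $i$, either $J_{i+1}\subseteq U$ or $J_i\subseteq\overline U$. Hence one side $\Sigma$ meets at most $2k+1$ core intervals.

Consider the maximal subwalks of routes inside $\Sigma$. Each of them is adjacent to a leaving arc or contains an end of a route. So there are at most $4k\kappa$ of them.

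Suppose the anchor of a representative lies in $\Sigma$. Its cell is released, so the part of $H$ between the two neighboring connectors is present in $G'$. If $\Sigma=U$, follow it from the anchor to the next connector. If $\Sigma=\overline U$, follow it from the previous connector to the anchor. Either this path contains a leaving arc, or the route of that connector meets $\Sigma$. Hence at most $5k\kappa$ representatives have their anchors in $\Sigma$.

For each maximal subwalk, at most two batches have anchors both inside and outside it. So at most $13k\kappa$ batches have any anchor in $\Sigma$.

Finally, suppose an arc of $P$ meets $\Sigma$ and its anchor is not in $\Sigma$. Then $y$ crosses the cut on the way from the anchor to the head of this arc. As $y$ is a circulation, it crosses the cut at most $2k$ times. So such arcs lie in at most $2k$ cells.

Altogether, the arcs of $P$ meeting $\Sigma$ have weight at most $8m(13k\kappa+1)+4k$. For large $M$ and then large $t$, this is less than $t/(80m)<w(P)/20$. ∎
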